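\documentclass{amsart}
\usepackage{amsmath,amssymb,mathrsfs}

\newcommand{\N}{\mathbb{N}}
\newcommand{\cB}{\mathscr{B}}
\newcommand{\cF}{\mathscr{F}}
\newcommand{\cJ}{\mathscr{J}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\gen}[1]{\langle #1\rangle}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\title[Closed ideals of operators on Tsirelson's space]{Classification of the closed ideals of operators on Tsirelson's space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The closed ideals of the algebra of bounded operators on a Banach space have been classified for only a few classical spaces. For Tsirelson's space $T$, Beanland, Kania, and Laustsen analyzed the ideals generated by a single basis projection. In this work, we determine the whole lattice. We prove that every closed ideal is generated by the basis projections it contains, and we identify the families of basis projections which occur. Up to an absolute constant, the distance from an operator to any non-zero closed ideal is determined by the norms of its compressions to intervals. As consequences, we show that the unit vector basis of $T$ has the factorization property, and we classify the complemented subspaces of $T$ up to mutual complementation.
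\end{abstract}

\maketitle

\section{Introduction}

A basic problem about a Banach space $X$ is to describe the closed two-sided ideals of the algebra $\cB(X)$ of its bounded operators. A solution tells us exactly when one operator can be approximated by sums of operators which factor through another. For separable classical spaces, the main results are the following.
\begin{itemize}
\item For $\ell_p$, $1\le p<\infty$, and for $c_0$, the compact operators form the only non-trivial closed ideal \cite{Calkin,GMF}.
\item For $(\bigoplus_n\ell_2^n)_{c_0}$ and its dual, there are exactly two non-trivial closed ideals \cite{LLR,LSZ}.
\item For $L_p$, $1<p\neq2<\infty$, and for $\ell_p\oplus\ell_q$, $1<p<q<\infty$, there are $2^{\mathfrak c}$ closed ideals \cite{JS,FSZ}, and no description of the lattice is known.
\end{itemize}
Most other separable spaces with a known lattice were built in order to have few operators, see for example \cite{AH}.

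Tsirelson's space $T$ \cite{Ts,FJ} is a reflexive space with an unconditional basis which contains no $\ell_p$ and no $c_0$. It has many operators. Beanland, Kania, and Laustsen \cite{BKL} showed that its basis projections already generate a complicated family of closed ideals, but their results do not describe the rest of the lattice.

In this work, we classify all closed ideals of $\cB(T)$. We do this by cutting the basis into intervals adapted to a given operator. The operator then factors approximately through the basis projection onto the cut points, and that projection factors through the operator.

\subsection{Paper Organization}
We state our results in Section \ref{sec:main}, say what they leave open in Section \ref{sec:outlook}, and discuss earlier work in Section \ref{sec:previous}. Section \ref{sec:notation} fixes notation and records the known facts about $T$ which we use. In Section \ref{sec:lemmas} we reduce the main theorem to four lemmas, which are proved in Sections \ref{sec:control}--\ref{sec:converse}. Section \ref{sec:consequences} contains the proofs of the consequences, and Section \ref{sec:extensions} treats the dual and the convexifications of $T$. Two finite-dimensional estimates are proved in Appendix \ref{sec:local}.

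\subsection{Compressions to Intervals and our Main Theorem}\label{sec:main}
The scalars may be real or complex. Let $(t_n)_{n\ge1}$ be the unit vector basis of $c_{00}$, and let $P_A$ be the coordinate projection associated with $A\subseteq\N$. The space $T$ is the completion of $c_{00}$ under the norm which satisfies
\begin{equation}\label{eq:norm}
\|x\|=\max\Big\{\|x\|_\infty,\ \frac12\sup\sum_{j=1}^k\|P_{E_j}x\|\Big\},
\end{equation}
where the supremum is over all finite sets $E_1<\dots<E_k$ with $k\le\min E_1$. We write $T_A$ for the range of $P_A$, and we measure how far its basis is from that of $\ell_1$ by
\[
\sigma(A):=\sup\{\|x\|_1: x\in T_A,\ \|x\|\le1\}\in[0,\infty].
\]

\begin{definition}
A set $A\subseteq\N$ \emph{controls} $B\subseteq\N$, written $B\preceq A$, if
\[
\sup\{\sigma(B\cap J): J\text{ an interval},\ J\cap A=\emptyset\}<\infty .
\]
A non-empty family $\cI$ of subsets of $\N$ is \emph{saturated} if it is closed under finite unions and contains every set controlled by one of its members.
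\end{definition}

Every saturated family contains all finite sets. For an operator $S\in\cB(T)$, the quantity which matters is the size of its compressions to the intervals left after removing $A$:
\[
\omega(S,A):=\sup\{\|P_JSP_J\|: J\text{ an interval},\ J\cap A=\emptyset\}.
\]

\begin{theorem}[Main Theorem]\label{th:main}
For a non-zero closed ideal $\cJ$ of $\cB(T)$, put $\cI(\cJ):=\{A\subseteq\N: P_A\in\cJ\}$.
\begin{enumerate}
\item The map $\cJ\mapsto\cI(\cJ)$ is an order isomorphism from the non-zero closed ideals of $\cB(T)$ onto the saturated families.
\item The ideal $\cJ$ is the closure of the set of operators which factor through $T_A$ for some $A\in\cI(\cJ)$.
\item There is an absolute constant $C$ such that, for all $\cJ$ and all $S\in\cB(T)$,
\begin{equation}\label{eq:distance}
C^{-1}\inf_{A\in\cI(\cJ)}\omega(S,A)\le\dist(S,\cJ)\le C\inf_{A\in\cI(\cJ)}\omega(S,A).
\end{equation}
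\end{enumerate}
\end{theorem}

Formula \eqref{eq:distance} ignores all matrix entries of $S$ which connect different intervals, although these entries need not be small. The reason is as follows. If an interval $J$ begins after the position $a$, then everything which $S$ sends into $J$ from the left lies in a subspace of dimension at most $a$. So far out in $T$, such a subspace is almost contained in a complemented copy of $\ell_1^N$ with $N$ not too large. The space $T_A$ has room for all of these copies at once, however sparse the infinite set $A$ may be.

The same argument decides when the identity factors through an operator.

\begin{theorem}\label{th:identity}
Let $S\in\cB(T)$. There are $U,V\in\cB(T)$ with $USV=I$ if and only if there are $\varepsilon>0$ and $M<\infty$ such that $\|P_JSP_J\|>\varepsilon$ for every interval $J$ with $\sigma(J)>M$. In particular, this holds whenever $\inf_n|t_n^*(St_n)|>0$.
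\end{theorem}

The last assertion says that $(t_n)$ has the \emph{factorization property}. This answers a question of Lechner, Motakis, M\"uller, and Schlumprecht \cite{LMMS}. Applying the method to projections, we obtain the following.

\begin{theorem}\label{th:complemented}
For every infinite-dimensional complemented subspace $X$ of $T$ there is $A\subseteq\N$ such that each of $X$ and $T_A$ is isomorphic to a complemented subspace of the other. The set $A$ is unique up to the relation $A\preceq A'\preceq A$.
\end{theorem}

Finally, we record some properties of $\cB(T)$ as a Banach algebra.

\begin{theorem}\label{th:algebra}
The quotient of $\cB(T)$ by any proper closed ideal is semisimple. Every homomorphism from $\cB(T)$ into a Banach algebra has closed range. The algebra $\cB(T)$ has exactly $2^{\mathfrak c}$ maximal ideals.
\end{theorem}

\subsection{Outlook}\label{sec:outlook}
Theorem \ref{th:complemented} stops short of an isomorphic classification. We do not prove that $X$ is isomorphic to $T_A$, or that $X$ has an unconditional basis. The usual decomposition method would require either that $X$ be isomorphic to its square or that $T_A$ be isomorphic to an infinite sum of copies of itself, and we have neither. The theorem does reduce the isomorphic classification to a Schr\"oder--Bernstein problem for the spaces $T_A$.

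\subsection{Previous Works on operators on Tsirelson's space}\label{sec:previous}
The closest earlier work is \cite{BKL}, where a closed ideal generated by one basis projection is called \emph{spatial}. It is shown there that the strictly singular operators on $T$ are compact, that the non-trivial spatial ideals have no minimal or maximal element, and that $\cB(T)$ has at least continuum many maximal ideals. The comparison of spatial ideals in terms of $\sigma$ is also due to these authors, who build on the work of Casazza, Johnson, and Tzafriri \cite{CJT}. Our Lemmas \ref{lem:control} and \ref{lem:converse} are versions of that comparison, and we include proofs because we need uniform constants. The new steps are Lemmas \ref{lem:upper} and \ref{lem:lower}, which concern arbitrary operators.

The approximation of finite-dimensional subspaces by spans of disjoint vectors goes back to Pe\l czy\'nski and Rosenthal \cite{PR}, and was used in spaces of Tsirelson type by W.~B.~Johnson \cite{WBJ}. Making an operator almost diagonal on a block basis is the standard approach to factorization, see \cite{LLM,LMMS}. The passage from quantitative factorization of idempotents to closed range of homomorphisms follows the pattern of \cite{AL}. The form of Theorem \ref{th:main} resembles the description of ideals of uniform Roe algebras by families of sets \cite{CW}.

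\section{Notation and Conventions}\label{sec:notation}

Intervals are intervals of $\N$ and may be empty or unbounded. The letter $C$ denotes an absolute constant whose value may change from line to line. We write $t_n^*$ for the coordinate functionals and $x\otimes f$ for the operator $z\mapsto f(z)x$. An operator $R$ is \emph{supported on} $J$ if $R=P_JRP_J$, and we identify such operators with operators on $T_J$. We put $\exp_1(s):=2^s$ and $\exp_{r+1}(s):=2^{\exp_r(s)}$.

The basis $(t_n)$ is normalized and $1$-unconditional, so $\|x\|_\infty\le\|x\|\le\|x\|_1$. The function $\sigma$ is monotone and subadditive. Since $T$ does not contain $\ell_1$, we have $\sigma(A)=\infty$ for every infinite $A$. Hence a finite set controls exactly the finite sets.

We use two classical facts, both of which hold with an absolute constant $C_0$.
\begin{itemize}
\item[(B)] (\cite{CJT}; see \cite[Chapter II]{CS}.) If $I_1<\dots<I_n$ are finite intervals and $x_j,y_j\in T_{I_j}$ satisfy $\|y_j\|\le\|x_j\|$, then $\|\sum_jy_j\|\le C_0\|\sum_jx_j\|$.
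\item[(D)] (\cite{CO}; see \cite[Chapter V]{CS}.) If $y_1,\dots,y_n\in T_{[n,\infty)}$ have pairwise disjoint supports, not necessarily successive, then $\sum_j\|y_j\|\le C_0\|\sum_jy_j\|$.
\end{itemize}
Suppose that $I_1<I_2<\cdots$ are finite intervals and that $R_j$ is supported on $I_j$. Then (B) gives
\begin{equation}\label{eq:block}
\Big\|\sum_jR_j\Big\|\le C_0\sup_j\|R_j\|,
\end{equation}
and the series converges strongly when the right-hand side is finite.

Finally, we put
\[
\cF(A):=\{UP_AV: U,V\in\cB(T)\}.
\]
This is the set of operators which factor through $T_A$. We let $\gen{A}$ be the closure of $\cF(A)$ if $A$ is infinite, and the ideal of compact operators if $A$ is finite.

\section{Precise Statement of the Lemmas and Proof of Main Theorem}\label{sec:lemmas}

We begin with the two finite-dimensional estimates, which are proved in Appendix \ref{sec:local}.

\begin{proposition}\label{prop:room}
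If $y_1,\dots,y_N\in T_{[s,\infty)}$ have disjoint supports and $N\le\exp_r(s)$, then $\sum_i\|y_i\|\le(4r+C_0)\|\sum_iy_i\|$. In particular, $\sigma(F)\le4r+C_0$ whenever $F\subseteq[s,\infty)$ and $|F|\le\exp_r(s)$.
\end{proposition}

\begin{proposition}\label{prop:local}
There is an absolute $r$ with the following property. Let $J$ be a non-empty finite interval, let $1\le m\le\min J$, and let $x_1,\dots,x_m$ lie in the unit ball of $T_J$. Then there are $N\le\min\{|J|,\exp_r(m)\}$ and operators $\alpha:T_J\to\ell_1^N$ and $\beta:\ell_1^N\to T_J$, with $\|\alpha\|\le C$ and $\|\beta\|\le1$, such that $\Pi:=\beta\alpha$ satisfies
\[
\|x_i-\Pi x_i\|\le C2^{-m},\qquad 1\le i\le m.
\]
The same holds for functionals $f_1,\dots,f_m$ in the unit ball of $T_J^*$, with the conclusion $\|f_i-f_i\Pi\|\le C2^{-m}$.
\end{proposition}

Our first lemma turns control into factorization.

\begin{lemma}\label{lem:control}
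Let $A$ be infinite, and suppose that $\sigma(B\cap J)\le M$ for every interval $J$ disjoint from $A$. Then $P_B=UP_AV$ with $\|U\|\|V\|\le C(M+1)$. Moreover, $\cF(A)$ is an ideal.
\end{lemma}

We prove Lemma \ref{lem:control} in Section \ref{sec:control}. It shows that $\gen{A}$ is always a closed ideal, namely the smallest non-zero closed ideal containing $P_A$. The next two lemmas compare an arbitrary operator with a basis projection, from above and from below.

\begin{lemma}\label{lem:upper}
For all $S\in\cB(T)$ and $A\subseteq\N$, we have $\dist(S,\gen{A})\le C\omega(S,A)$.
\end{lemma}

\begin{lemma}\label{lem:lower}
Let $I_1<I_2<\cdots$ be an infinite sequence of finite intervals with $\|P_{I_j}SP_{I_j}\|>\varepsilon>0$ for all $j$, and let $A:=\{\max I_j:j\ge1\}$. Then there is a cofinite subset $A_0$ of $A$ such that
\[
P_{A_0}=USV,\qquad\|U\|\|V\|\le C/\varepsilon .
\]
Moreover, $P_A=U'SV'$ for some $U',V'\in\cB(T)$.
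\end{lemma}

We prove these in Sections \ref{sec:upper} and \ref{sec:lower}. The last lemma, proved in Section \ref{sec:converse}, is the converse of the first.

\begin{lemma}\label{lem:converse}
If $P_B\in\cF(A)$, then $B\preceq A$.
\end{lemma}

We also use a standard observation about an idempotent $Q\neq0$:
\begin{equation}\label{eq:idempotent}
R\in\cF(A)\ \text{ and }\ \|Q-R\|<\|Q\|^{-2}\quad\Longrightarrow\quad Q\in\cF(A).
\end{equation}
Indeed, $E:=Q(R-Q)Q$ has norm less than one, and $Q=(I+E)^{-1}QRQ$.

Lemmas \ref{lem:upper} and \ref{lem:lower} will be applied to the same set, which we now define.

\begin{definition}[Cut points]\label{def:cuts}
Let $S\in\cB(T)$ and $\varepsilon>0$. Put $a_0:=0$. Given $a_{j-1}$, let $a_j$ be the least $a>a_{j-1}$ such that
\[
\|P_{(a_{j-1},a]}\,S\,P_{(a_{j-1},a]}\|>\varepsilon,
\]
and stop if there is no such $a$. We let $A_\varepsilon(S):=\{a_1,a_2,\dots\}$.
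\end{definition}

By minimality, and by passing to a strong limit on the unbounded interval if the process stops,
\begin{equation}\label{eq:cuts}
\omega(S,A_\varepsilon(S))\le\varepsilon .
\end{equation}
If $A_\varepsilon(S)$ is infinite, then Lemma \ref{lem:lower} applies to it with $I_j=(a_{j-1},a_j]$.

\begin{proof}[Proof of Theorem \ref{th:main}]
Let $\cJ$ be a non-zero closed ideal, so that $\cJ$ contains the compact operators. The family $\cI(\cJ)$ is closed under finite unions because $P_{A\cup B}=P_A+P_B-P_AP_B$. It is therefore saturated, by Lemma \ref{lem:control} and because finite sets control only finite sets.

We first prove (3). If $A\in\cI(\cJ)$, then $\gen{A}\subseteq\cJ$, so the upper bound is Lemma \ref{lem:upper}. For the lower bound, let
\[
0<\varepsilon<\inf_{A\in\cI(\cJ)}\omega(S,A).
\]
By \eqref{eq:cuts}, the set $A_\varepsilon(S)$ is not in $\cI(\cJ)$. It is therefore infinite, and none of its cofinite subsets is in $\cI(\cJ)$. Lemma \ref{lem:lower} gives
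\begin{equation}\label{eq:witness}
USV=P_{A_0}\notin\cJ,\qquad\|U\|\|V\|\le C/\varepsilon .
\end{equation}
A non-zero idempotent of $\cB(T)/\cJ$ has norm at least one. Hence $1\le(C/\varepsilon)\dist(S,\cJ)$, which proves (3). In particular, $\cJ$ is determined by $\cI(\cJ)$, and $\cJ\subseteq\cJ'$ if and only if $\cI(\cJ)\subseteq\cI(\cJ')$.

Now let $\cI$ be any saturated family, and consider $\bigcup_{A\in\cI}\cF(A)$. If all members of $\cI$ are finite, this is the ideal of finite rank operators. Otherwise it is the directed union of the ideals $\cF(A)$ over the infinite $A\in\cI$. In both cases its closure $\cJ_\cI$ is a non-zero closed ideal, and $\cI\subseteq\cI(\cJ_\cI)$. Conversely, if $0\ne P_B\in\cJ_\cI$, then \eqref{eq:idempotent} shows that $P_B\in\cF(A)$ for some $A\in\cI$. Lemma \ref{lem:converse} gives $B\preceq A$, so $B\in\cI$. Thus $\cI(\cJ_\cI)=\cI$, which completes the proof of (1). Taking $\cI=\cI(\cJ)$ gives (2).
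\end{proof}

\section{Proof that control implies factorization (Lemma \ref{lem:control})}\label{sec:control}

Write $A=\{a_1<a_2<\cdots\}$, and put $a_0:=0$ and $K_j:=(a_{j-1},a_j]$. Then $\sigma(B\cap K_j)\le M+1$. We group the $K_j$ into consecutive intervals $L_1<L_2<\cdots$. Let $L_1:=K_1$, and let $L_{i+1}$ be the union of the next $\max L_i$ of the intervals $K_j$.

The number of $K_j$ which make up $L_i$ is at most $\min L_i$, so they may be used in \eqref{eq:norm}. It follows that
\[
\sigma(B\cap L_i)\le2(M+1),\qquad\sigma(A\cap L_i)\le2 .
\]
We also have $|B\cap L_i|\le\max L_i=|A\cap L_{i+1}|$. Choose injections $\pi_i:B\cap L_i\to A\cap L_{i+1}$, and define
\[
V_i:=\sum_{n\in B\cap L_i}t_{\pi_i(n)}\otimes t_n^*,\qquad
U_i:=\sum_{n\in B\cap L_i}t_n\otimes t_{\pi_i(n)}^* .
\]
Then $\|V_ix\|\le\|P_{B\cap L_i}x\|_1\le2(M+1)\|x\|$, and in the same way $\|U_i\|\le2$. Both operators are supported on $L_i\cup L_{i+1}$. We apply \eqref{eq:block} separately to even and to odd $i$, and find that $V:=\sum_iV_i$ and $U:=\sum_iU_i$ satisfy $\|U\|\|V\|\le C(M+1)$. By construction, $UP_AV=P_B$.

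To see that $\cF(A)$ is an ideal, we need only check that it is closed under addition. Let $A_1$ and $A_2$ consist of the $a_j$ with $j$ odd and with $j$ even. Each of these sets controls $A$. By what we have just proved, any $R_1,R_2\in\cF(A)$ can be written as $R_i=X_iP_{A_i}Y_i$, and then
\[
R_1+R_2=(X_1P_{A_1}+X_2P_{A_2})\,P_A\,(P_{A_1}Y_1+P_{A_2}Y_2).
\]
This proves Lemma \ref{lem:control}.

\section{Proof that small compressions give an approximate factorization (Lemma \ref{lem:upper})}\label{sec:upper}

If $A$ is finite, let $J$ be an unbounded interval disjoint from $A$. Then $S-P_JSP_J$ has finite rank, and the claim follows. We may therefore assume that $A=\{a_1<a_2<\cdots\}$ is infinite and, by homogeneity, that $\|S\|\le1$. Put $J_j:=(a_j,a_{j+1})$ for $j\ge1$. Indices $j$ for which $J_j$ is empty are omitted below.

We apply Proposition \ref{prop:local} twice on $J_j$, with $m=a_j$: once to the vectors $P_{J_j}St_n$ and once to the functionals $t_n^*SP_{J_j}$, where $1\le n\le a_j$. Call the resulting operators $\Pi_j$ and $\Pi_j'$, and put
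\[
\Lambda_j:=P_{J_j}-\Pi_j,\qquad\Lambda_j':=P_{J_j}-\Pi_j' .
\]
These operators are supported on $J_j$ and have norm at most $C$. Summing the estimates of Proposition \ref{prop:local} over $n\le a_j$ gives
\begin{equation}\label{eq:offdiag}
\|\Lambda_jSP_{[1,a_j]}\|\le Ca_j2^{-a_j},\qquad
\|P_{[1,a_j]}S\Lambda_j'\|\le Ca_j2^{-a_j}.
\end{equation}
By \eqref{eq:block}, the operators $\Lambda:=\sum_j\Lambda_j$ and $\Lambda':=\sum_j\Lambda_j'$ have norm at most $C$.

\subsection{The operator $S-\Lambda S\Lambda'$ factors through $T_A$}
The operator $\Pi_j$ factors through $\ell_1^{N_j}$, where $N_j\le\min\{|J_j|,\exp_r(a_j)\}$. Let $F_j$ consist of the first $N_j$ points of $J_j$. Proposition \ref{prop:room} gives $\sigma(F_j)\le C$, so $T_{F_j}$ is $C$-isomorphic to $\ell_1^{N_j}$. We can therefore write $\Pi_j=\beta_jP_{F_j}\alpha_j$, where $\alpha_j$ and $\beta_j$ are supported on $J_j$ and have norm at most $C$. With $F:=\bigcup_jF_j$, estimate \eqref{eq:block} shows that
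\[
\sum_j\Pi_j=\Big(\sum_j\beta_j\Big)P_F\Big(\sum_j\alpha_j\Big)\in\cF(F).
\]
The set $A$ controls both $F$ and $A\cup[1,a_1)$. Lemma \ref{lem:control} now gives
\[
I-\Lambda=P_{A\cup[1,a_1)}+\sum_j\Pi_j\in\cF(A).
\]
The same argument gives $I-\Lambda'\in\cF(A)$, and hence
\[
S-\Lambda S\Lambda'=(I-\Lambda)S+\Lambda S(I-\Lambda')\in\cF(A).
\]

\subsection{The operator $\Lambda S\Lambda'$ is block diagonal up to a compact operator}
We sort the blocks $\Lambda_jS\Lambda_k'$ according to whether $j=k$, $j>k$, or $j<k$. Comparing matrix entries, we obtain
\[
\Lambda S\Lambda'=\sum_j\Lambda_jS\Lambda_j'
+\sum_j\Lambda_jSP_{[1,a_j]}\Lambda'
+\sum_k\Lambda P_{[1,a_k]}S\Lambda_k' .
\]
The last two series consist of finite rank operators and converge absolutely by \eqref{eq:offdiag}. Their sums therefore lie in $\gen{A}$. The $j$th term of the first series is supported on $J_j$ and has norm at most $C\|P_{J_j}SP_{J_j}\|\le C\omega(S,A)$. By \eqref{eq:block}, the sum of the first series has norm at most $C\omega(S,A)$. This proves Lemma \ref{lem:upper}.

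\section{Proof that large compressions factor a basis projection (Lemma \ref{lem:lower})}\label{sec:lower}

We first reduce to an operator with unit diagonal. We then make it almost diagonal on a subset of $A$ which is still dense enough to control $A$.

Put $a_j:=\max I_j$. Choose a unit vector $x_j\in T_{I_j}$ and a functional $f_j=f_jP_{I_j}$ with $\|f_j\|\le1/\varepsilon$ and $f_j(Sx_j)=1$. By \eqref{eq:block}, the operators
\[
V_0:=\sum_jx_j\otimes t_{a_j}^*,\qquad U_0:=\sum_jt_{a_j}\otimes f_j
\]
satisfy $\|U_0\|\|V_0\|\le C/\varepsilon$. Let $R:=U_0SV_0$ and $\rho:=\|R\|$, and write $R_{nn'}:=t_n^*(Rt_{n'})$. Then $R_{nn}=1$ for every $n\in A$.

Fix an absolute integer $c$ such that, for every $k$, a disc of radius $2$ can be partitioned into at most $(c2^k)^2$ sets of diameter at most $2^{-k}$. Split $A$ into consecutive sets $H_1<H_2<\cdots$ with
\[
|H_k|=(2^k+1)(c2^k)^{4k}.
\]
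We have $\min H_k\ge k$, and $|H_k|\le\exp_r(k)$ for an absolute $r$. Proposition \ref{prop:room} therefore gives
\begin{equation}\label{eq:Hk}
\sigma(H_k)\le C\quad\text{for all }k.
\end{equation}

We claim that there are distinct $n_k,n_k'\in H_k$ such that $y_k:=t_{n_k}-t_{n_k'}$ and $g_k:=\frac12(t_{n_k}^*-t_{n_k'}^*)$ satisfy
\begin{equation}\label{eq:almostdiag}
|g_l(Ry_k)-\delta_{lk}|\le C\rho\,2^{-\max\{k,l\}}\quad\text{for all }k,l.
\end{equation}
Suppose that the choice has been made for all $l<k$. To each $n\in H_k$ we attach the $2(k-1)$ scalars
\[
g_l(Rt_n),\qquad t_n^*(Ry_l),\qquad l<k,
\]
all of modulus at most $2\rho$. By the pigeonhole principle, there is $H\subseteq H_k$ with $|H|=2^k+1$ on which each of these scalars varies by at most $\rho2^{-k}$. Any two distinct points of $H$ then give the required bounds on $g_l(Ry_k)$ and $g_k(Ry_l)$ for $l<k$.

It remains to arrange the diagonal estimate. By \eqref{eq:Hk},
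\[
\sum_{n,n'\in H}|R_{nn'}|=\sum_{n'\in H}\|P_HRt_{n'}\|_1\le C\rho|H|.
\]
There are $2^{k-1}|H|$ unordered pairs of distinct points in $H$. One of them, which we take as $\{n_k,n_k'\}$, must satisfy $|R_{n_kn_k'}|+|R_{n_k'n_k}|\le C\rho2^{-k}$. Since
\[
g_k(Ry_k)=1-\tfrac12\big(R_{n_kn_k'}+R_{n_k'n_k}\big),
\]
the claim follows.

The right-hand side of \eqref{eq:almostdiag} is summable over $(k,l)$. Choose $k_0$ so that its sum over $k,l\ge k_0$ is at most $\frac12$. Put $b_k:=\max H_k$ and $A':=\{b_k:k\ge k_0\}$, and define
\[
V_1:=\sum_{k\ge k_0}y_k\otimes t_{b_k}^*,\qquad U_1:=\sum_{k\ge k_0}t_{b_k}\otimes g_k .
\]
These operators have norm at most $C$ by \eqref{eq:block}. Moreover, $U_1RV_1=P_{A'}+E$, where $E=P_{A'}EP_{A'}$ and $\|E\|\le\frac12$. Therefore
\[
P_{A'}=\big((I+E)^{-1}U_1U_0\big)\,S\,\big(V_0V_1\big),
\]
and the product of the norms of the two outer factors is at most $C/\varepsilon$. Note that $\rho$ has affected only the choice of $k_0$.

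Finally, let $A_0:=\bigcup_{k\ge k_0}H_k$. An interval disjoint from $A'$ meets $A_0$ in a subset of a single $H_k$. By \eqref{eq:Hk} and Lemma \ref{lem:control}, $P_{A_0}$ factors through $P_{A'}$ with an absolute constant. This gives the first assertion of Lemma \ref{lem:lower}. The second follows from Lemma \ref{lem:control}, since $A\preceq A_0$.

\section{Proof that factorization implies control (Lemma \ref{lem:converse})}\label{sec:converse}

We need a special case of the theorem of Lindenstrauss and Pe\l czy\'nski \cite{LP} on unconditional bases in $\ell_1$. We include the short proof.

\begin{lemma}\label{lem:LP}
Let $F$ be finite, and let $\alpha:T_F\to\ell_1^N$ and $\beta:\ell_1^N\to T_F$ be such that $\beta\alpha$ is the identity. Then $\sigma(F)\le C\|\alpha\|^2\|\beta\|^2$.
\end{lemma}

\begin{proof}
Write $(\alpha_{kn})$ and $(\beta_{nk})$ for the matrices of $\alpha$ and $\beta$, and let $x=\sum_nx_nt_n\in T_F$. Khintchine's inequality and unconditionality give
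\begin{equation}\label{eq:khintchine}
\sum_k\Big(\sum_n|\alpha_{kn}x_n|^2\Big)^{1/2}\le C\,\mathbb{E}\Big\|\alpha\sum_n\pm x_nt_n\Big\|_1\le C\|\alpha\|\|x\|.
\end{equation}
By Minkowski's inequality, the left-hand side is at least $(\sum_n|x_n|^2\|\alpha t_n\|_1^2)^{1/2}$. Since $\|\alpha t_n\|_1\ge1/\|\beta\|$, we obtain $\|x\|_2\le C\|\alpha\|\|\beta\|\|x\|$. In particular, each column of $\beta$ has Euclidean norm at most $C\|\alpha\|\|\beta\|^2$. Now $\sum_k\beta_{nk}\alpha_{kn}=1$ for each $n$, so the Cauchy--Schwarz inequality and \eqref{eq:khintchine} give
\[
\|x\|_1\le\sum_k\Big(\sum_n|\beta_{nk}|^2\Big)^{1/2}\Big(\sum_n|\alpha_{kn}x_n|^2\Big)^{1/2}\le C\|\alpha\|^2\|\beta\|^2\|x\|.\qedhere
\]
\end{proof}

We now prove Lemma \ref{lem:converse}. If $A$ is finite, then $P_B$ has finite rank, so $B$ is finite and $B\preceq A$. Suppose then that $A=\{a_1<a_2<\cdots\}$ is infinite and that $P_B=UW$, where $W=P_AW$. After rescaling, we may assume that $\|W\|\le1$.

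Let $J:=(a_j,a_{j+1})$, and suppose that $F:=B\cap J$ is non-empty. Since $P_JW=0$, every $z\in T_F$ satisfies
\begin{equation}\label{eq:split}
z=P_FU\big(P_{[1,a_j]}Wz+P_{[a_{j+1},\infty)}Wz\big).
\end{equation}
We show that both terms nearly factor through $\ell_1$.

For the first term, we apply Proposition \ref{prop:local} on $J$ to the functionals $t_n^*WP_J$, $n\le a_j$. This gives an operator $\Pi'$ with
\[
\|P_{[1,a_j]}W(z-\Pi'z)\|\le Ca_j2^{-a_j}\|z\|.
\]
For the second term, choose a finite interval $J'=[a_{j+1},b]$ so long that $\|P_{(b,\infty)}Wt_n\|\le2^{-a_{j+1}}$ for all $n\le a_{j+1}$. We apply Proposition \ref{prop:local} on $J'$ to the vectors $P_{J'}Wt_n$, $n\le a_{j+1}$. This gives an operator $\Pi$ with
\[
\|P_{[a_{j+1},\infty)}Wz-\Pi P_{J'}Wz\|\le Ca_{j+1}2^{-a_{j+1}}\|z\|.
\]
By \eqref{eq:split}, for all sufficiently large $j$ the operator
\[
z\longmapsto P_FU\big(P_{[1,a_j]}W\Pi'z+\Pi P_{J'}Wz\big)
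\]
is within $\frac12$ of the identity of $T_F$. It factors through a space $\ell_1^{N'}\oplus_1\ell_1^{N}$, and the product of the norms of the two factors is at most $C\|U\|$. Composing with its inverse, we obtain such a factorization of the identity. Lemma \ref{lem:LP} then gives $\sigma(F)\le C\|U\|^2$.

Only finitely many maximal intervals disjoint from $A$ remain, and each of them is finite. Hence $B\preceq A$. This proves Lemma \ref{lem:converse}.

\section{Proofs of Theorems \ref{th:identity}, \ref{th:complemented}, and \ref{th:algebra}}\label{sec:consequences}

\begin{proof}[Proof of Theorem \ref{th:identity}]
Suppose that the condition on intervals holds, and let $A:=A_\varepsilon(S)$. By \eqref{eq:cuts}, every interval $J$ disjoint from $A$ has $\sigma(J)\le M$. Thus $A$ is infinite and $\N\preceq A$. The identity factors through $P_A$ by Lemma \ref{lem:control}, and $P_A$ factors through $S$ by Lemma \ref{lem:lower}.

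Conversely, let $USV=I$ and $A:=A_\varepsilon(S)$. Lemma \ref{lem:upper} gives $\dist(I,\gen{A})\le C\varepsilon\|U\|\|V\|$, which is less than one when $\varepsilon$ is small. Then $I\in\gen{A}$, so $A$ is infinite. By \eqref{eq:idempotent} and Lemma \ref{lem:converse}, there is $M_0$ such that $\sigma(J)\le M_0$ for all intervals $J$ disjoint from $A$. By Definition \ref{def:cuts}, an interval $J$ with $\|P_JSP_J\|\le\varepsilon$ contains at most one point of $A$, and so it satisfies $\sigma(J)\le2M_0+1$.

The last assertion holds because $\|P_JSP_J\|\ge|t_n^*(St_n)|$ for every $n\in J$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:complemented}]
Let $Q$ be a projection onto $X$, and let $A:=A_\varepsilon(Q)$. By Lemma \ref{lem:upper}, we may take $\varepsilon$ so small that $\dist(Q,\gen{A})<1$. An idempotent of norm less than one is zero, so $Q\in\gen{A}$. Since $Q$ is not compact, $A$ is infinite, and \eqref{eq:idempotent} gives $Q\in\cF(A)$. Thus the identity of $X$ factors through $T_A$. By Lemma \ref{lem:lower}, the identity of $T_A$ factors through $X$. These two factorizations give the complemented embeddings. Uniqueness follows from Lemma \ref{lem:converse}.
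\end{proof}

\begin{proof}[Proof of Theorem \ref{th:algebra}]
Let $\cJ$ be a proper closed ideal and let $S\notin\cJ$. There is an idempotent
\begin{equation}\label{eq:quant}
USV\notin\cJ\quad\text{with}\quad\|U\|\|V\|\le C/\dist(S,\cJ).
\end{equation}
For $\cJ\ne0$ this follows from \eqref{eq:distance} and \eqref{eq:witness}. For $\cJ=0$ we may take $U$ and $V$ of rank one. The Jacobson radical contains no non-zero idempotent, so $\cB(T)/\cJ$ is semisimple.

Next, $T$ is isomorphic to $T\oplus T$ \cite{CJT}. B.~E.~Johnson \cite{BEJ} proved that, for a space isomorphic to its square, every homomorphism from its algebra of operators into a Banach algebra is continuous. Let $\theta\ne0$ be such a homomorphism on $\cB(T)$, and apply \eqref{eq:quant} to $\cJ=\ker\theta$. Since $\theta(USV)$ is a non-zero idempotent, we obtain
\[
\dist(S,\ker\theta)\le C\|\theta\|^2\|\theta(S)\|.
\]
Hence $\theta$ has closed range.

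Finally, partition $\N$ into finite intervals $I_1<I_2<\cdots$ with $\sigma(I_n)\ge n$, and put $A_D:=\bigcup_{n\in D}I_n$ for $D\subseteq\N$. If $D$ has infinite complement, then $A_D$ does not control $\N$, so $\gen{A_D}$ is proper. For a free ultrafilter $\mathcal U$, the ideals $\gen{A_D}$ with $D\notin\mathcal U$ form a directed family, and their union lies in a maximal ideal. Distinct ultrafilters give distinct maximal ideals, because $P_{A_D}+P_{A_{\N\setminus D}}=I$. There are $2^{\mathfrak c}$ free ultrafilters and $\cB(T)$ has cardinality $\mathfrak c$, so there are exactly $2^{\mathfrak c}$ maximal ideals.
\end{proof}

\section{Extensions to the dual and to the convexifications}\label{sec:extensions}

Since $T$ is reflexive, $S\mapsto S^*$ is an isometric anti-isomorphism of $\cB(T)$ onto $\cB(T^*)$, and it takes basis projections to basis projections. Theorem \ref{th:main} therefore holds, with the same saturated families, for Tsirelson's original space $T^*$.

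For $1<p<\infty$, let $T^{(p)}$ be the $p$-convexification of $T$, in which the norm of $x$ is $\||x|^p\|^{1/p}$.

\begin{theorem}
For every non-zero closed ideal $\cJ$ of $\cB(T^{(p)})$, the family $\cI(\cJ)$ is saturated, and parts (2) and (3) of Theorem \ref{th:main} hold with a constant depending on $p$.
\end{theorem}

\begin{proof}
Fact (B) passes to $T^{(p)}$ on taking $p$th roots. For disjoint vectors in $T^{(p)}$ we always have $\|\sum_iy_i\|^p\le\sum_i\|y_i\|^p$, and under the hypotheses of Proposition \ref{prop:room} the reverse inequality holds up to the factor $4r+C_0$. The proofs of Proposition \ref{prop:local} and of Lemmas \ref{lem:control} and \ref{lem:upper} therefore apply with $\ell_p$ in place of $\ell_1$ and $\sigma^{1/p}$ in place of $\sigma$.

In the proof of Lemma \ref{lem:lower}, we replace the factor $2^k+1$ in $|H_k|$ and $|H|$ by $\lceil2^{pk}\rceil+1$. The estimate $\sum_{n,n'\in H}|R_{nn'}|^p\le C\rho^p|H|$ then produces a pair satisfying \eqref{eq:almostdiag}, and the rest of that proof is unchanged.

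The proofs of saturation and of (3) used only these three lemmas. For (2), let $S\in\cJ$. By (3), $\omega(S,A)$ is arbitrarily small for suitable $A\in\cI(\cJ)$, and Lemma \ref{lem:upper} gives the required approximation.
\end{proof}

\appendix

\section{Proof of the finite-dimensional estimates (Propositions \ref{prop:room} and \ref{prop:local})}\label{sec:local}

\begin{proof}[Proof of Proposition \ref{prop:room}]
Using singletons in \eqref{eq:norm} gives $\sigma([u,2u))\le2$. The interval $[u,2^u)$ is covered by the $u$ successive intervals $[2^iu,2^{i+1}u)$, $0\le i<u$. A second use of \eqref{eq:norm} therefore gives $\sigma([u,2^u))\le4$. Put $n:=\exp_r(s)$. The interval $[s,n)$ is a union of $r$ intervals of the form $[u,2^u)$, so $\sigma([s,n))\le4r$. With $y:=\sum_iy_i$, disjointness and (D) give
\[
\sum_i\|y_i\|\le\|P_{[s,n)}y\|_1+\sum_i\|P_{[n,\infty)}y_i\|\le(4r+C_0)\|y\|.\qedhere
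\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:local}]
Let $u:=\sum_i|x_i|$, so that $\|u\|\le m$. Partition $\supp u$ into non-empty sets $E_1,\dots,E_N$ such that each ratio $x_i(n)/u(n)$ varies by at most $2^{-m}/m$ on each $E_k$. These ratios lie in the unit disc, so we can do this with
\[
N\le(Cm2^m)^{2m}\le\exp_r(m)
\]
for an absolute $r$. Clearly $N\le|J|$. Put $v_k:=P_{E_k}u/\|P_{E_k}u\|$. Each $x_i$ differs from a linear combination of the $v_k$ by a vector which is dominated coordinatewise by $2^{-m}u/m$. Hence $x_i$ is within $2^{-m}$ of the span of the $v_k$.

Choose norm one functionals $g_k=g_kP_{E_k}$ with $g_k(v_k)=1$, and define
\[
\alpha x:=(g_k(x))_{k\le N},\qquad\beta(c_1,\dots,c_N):=\sum_kc_kv_k .
\]
Then $\|\beta\|\le1$, and Proposition \ref{prop:room} gives $\|\alpha x\|_1\le\sum_k\|P_{E_k}x\|\le C\|x\|$. The operator $\Pi=\beta\alpha$ fixes every $v_k$, so
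\[
\|x_i-\Pi x_i\|\le(1+\|\Pi\|)2^{-m}\le C2^{-m}.
\]

For functionals, we make the same partition for $\sum_i|f_i|$ in $T_J^*$, whose basis is also $1$-unconditional. This gives norm one functionals $g_k=g_kP_{E_k}$ whose span is within $2^{-m}$ of every $f_i$. Choose unit vectors $v_k\in T_{E_k}$ with $g_k(v_k)=1$, and define $\alpha$ and $\beta$ by the same formulas. Then $g_k\Pi=g_k$ for every $k$, and so $\|f_i-f_i\Pi\|\le C2^{-m}$.
\end{proof}

\end{document}
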